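\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mo}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ee}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the multifractality of polygonal vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the evolution under the binormal flow
$$X_t=X_x\times X_{xx}$$
of a closed planar polygon with commensurable sides, defined as the limit of the smooth solutions obtained by rounding its corners. We prove that the trajectory of every corner is a multifractal function of time. Its spectrum of singularities on $[1/2,3/4]$ is $4\alpha-2$, as for Riemann's non-differentiable function, and it obeys the Frisch--Parisi formalism. The angles need not be small. For a regular polygon, the H\"older exponent equals that of Riemann's function at every irrational time, and the rescaled trajectory converges to that function as the number of sides grows. This proves the behaviour found numerically by de la Hoz and Vega.
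\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the regularity in time of the solutions of the {\it Localized Induction Approximation} (LIA), or binormal flow,
\begin{equation}\label{LIA}
X_t=X_x\times X_{xx},\qquad |X_x|=1,
\end{equation}
whose initial datum is a polygon. The curve $X(t,\cdot)$ models a vortex filament in $\R^3$. Let $T=X_x$, and let $(e_1,e_2,T)$ be a positively oriented parallel frame, so that
\begin{equation}\label{frame}
T_x=(\Re u)e_1+(\Im u)e_2,\qquad (e_1+ie_2)_x=-uT.
\end{equation}
By the Hasimoto transformation \cite{Ha}, the {\it filament function} $u$ solves
\begin{equation}\label{NLS}
iu_t+u_{xx}+\frac u2\big(|u|^2-A(t)\big)=0
\end{equation}
for some real $A(t)$. A corner of the curve is a Dirac mass in $u$, which is critical for the scaling of (\ref{NLS}).

A single corner evolves into one of the self-similar solutions of \cite{GRV}, and its vertex moves like $\sqrt t$. The stability of these solutions was studied by Banica and Vega \cite{BV1}, and that of the self-similar spirals by Guti\'errez and Vega \cite{GV}. These works treat one singular event. On a closed polygon the waves emitted by the corners keep returning, and singular events are expected at a dense set of times.

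The regular polygon was simulated by Jerrard and Smets \cite{JS2} and by de la Hoz and Vega \cite{HV1,HV2}. Assuming uniqueness, the latter authors showed that the curve is a skew polygon at rational times (see also \cite{CH}). They observed numerically that the trajectory of a corner looks multifractal, and that as the number of sides grows it approaches
\begin{equation}\label{phi}
\phi(t)=it+\sum_{n\ne0}\frac{1-e^{-4\pi^2in^2t}}{4\pi^2n^2},
\end{equation}
a complex form of Riemann's non-differentiable function.

The interest of this observation comes from turbulence. For a continuous function $f$, let
\begin{equation}\label{alpha}
\alpha_f(t)=\liminf_{h\to0}\frac{\log|f(t+h)-f(t)|}{\log|h|}.
\end{equation}
When it is less than $1$, this is the pointwise H\"older exponent. The {\it spectrum of singularities} $d(\alpha)$ is the Hausdorff dimension of $\{\alpha_f=\alpha\}$. Jaffard \cite{Ja} proved that Riemann's function has $d(\alpha)=4\alpha-2$ on $[1/2,3/4]$, and that it satisfies the formula proposed by Frisch and Parisi \cite{FP} for turbulent velocities. One would like to know whether the nonlinear equation (\ref{LIA}) itself produces such trajectories. We refer to \cite{DMV} for a recent account of this subject.

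The closest rigorous results are those of Banica and Vega \cite{BV3} and of Banica, Eceizabarrena, Nahmod and Vega \cite{BENV}, which rest on the theory of open polygonal lines in \cite{BV2}. There the trajectories are smooth for $t>0$. Multifractality is proved for their limit, an explicit Fourier series, as the number of corners tends to infinity and the angles tend to zero. To our knowledge, no solution of (\ref{LIA}) was known to have a multifractal trajectory. We prove that this happens for each fixed polygon in a large class.

We first fix some notation. We write $\ee(y)=e^{2\pi iy}$ and, throughout the paper,
$$
\tau=2\pi t,\qquad \theta(t,x)=\sum_{n\in\Z}\ee(nx-n^2\tau)=e^{it\partial_x^2}\sum_{j\in\Z}\delta_j .
$$
A time $t$ is called {\it rational} if $\tau$ is rational. Fractions $p/q$ are in lowest terms, with $q\ge1$.

The filament function of a polygonal line is a sum of masses $a\delta_x$ with $|a|<\pi$. At $x$ the frame rotates by the angle $|a|$, and $T$ turns towards $(\Re a)e_1+(\Im a)e_2$. We call $X_0$ a {\it rational polygon} if, after a dilation and a shift of the parameter, its filament function is
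\begin{equation}\label{data}
u_0=\sum_{j\in\Z}a_j\delta_{j/M}\neq0,\qquad a_{j+M}=a_j,\qquad |a_j|<\pi .
\end{equation}
We always use this normalization. Some of the $a_j$ may vanish. Every closed planar polygon with commensurable sides and exterior angles less than $\pi$ is rational. The same holds for skew polygons if the parallel frame returns rotated by a rational multiple of $\pi$. The regular $n$-gon with unit sides has $M=1$ and $a_0=2\pi/n$.

A {\it rounding} of $X_0$ is a sequence of curves $X_0^\nu$ with $1$-periodic filament functions $\sum_ja_j\varphi^\nu_j$, where the $\varphi_j^\nu\ge0$ are smooth, have integral one, and have supports shrinking to $j/M$. We give $X_0^\nu$ the position and frame of $X_0$ at $x_*=1/(2M)$. For example, one may replace each corner of a closed polygon by a small convex arc and restore the length by a dilation. Let $X^\nu$ be the global smooth solution of (\ref{LIA}) with datum $X_0^\nu$. The following preliminary result defines the object of study.

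\begin{proposition}\label{P}
Let $X_0$ be a rational polygon. Then $X^\nu$ converges locally uniformly on $\R^2$ to a limit $X$ that does not depend on the rounding, and $|X_x|=1$. At every rational time, $X(t,\cdot)$ is a polygonal line with filament function
\begin{equation}\label{talbot}
u^t=\sum_{j=0}^{M-1}A_j(t)\,\theta(t,\cdot-j/M),\qquad A_j(t)\in\C,
\end{equation}
and the angles $\rho$ of its corners in one period satisfy
\begin{equation}\label{cons}
-\sum\log\cos(\rho/2)=\mathcal I:=-\sum_{j=0}^{M-1}\log\cos(|a_j|/2).
\end{equation}
\end{proposition}

From now on $x_0$ is a corner of $X_0$ in the statements of this section, and $\alpha(t)$ is the exponent (\ref{alpha}) of $t\mapsto X(t,x_0)$. We can now state the main theorem.

\begin{theorem}\label{T1}
Let $X_0$ be a rational polygon, $x_0$ any of its corners, and $t_*>0$. Then $\alpha(t)\ge1/2=\alpha(0)$ for all $t$, and
$$
\dim_H\{t\in[0,t_*]:\ \alpha(t)=\alpha\}=4\alpha-2\qquad\text{for all }\ \tfrac12\le\alpha\le\tfrac34 .
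$$
\end{theorem}

For regular polygons we obtain the exponent itself. If $\tau$ is irrational, let $\mu(\tau)$ be the supremum of the $\mu$ such that $|\tau-p/q|\le q^{-\mu}$ for infinitely many $p/q$. Define $\mu^*(\tau)$ in the same way, using only $q\not\equiv2\pmod4$.

\begin{theorem}\label{T2}
Let $X_0$ be the regular $n$-gon with unit sides, $n\ge3$. Then at every irrational time
\begin{equation}\label{exact}
\alpha(t)=\frac12+\frac1{2\mu^*(\tau)} .
\end{equation}
Moreover, $\alpha(t)=1/2$ if $\tau=p/q$ with $q\not\equiv2\pmod 4$.
\end{theorem}

The right-hand side of (\ref{exact}) is Jaffard's formula for Riemann's function. Thus, even for the triangle, the nonlinearity changes the exponent at no irrational time. The proof of Theorem~\ref{T1} also gives the structure functions.

\begin{corollary}\label{C}
Under the assumptions of Theorem~\ref{T1}, for every $r>0$ and as $h\to0^+$,
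$$
\int_0^{t_*}|X(t+h,x_0)-X(t,x_0)|^r\,dt=h^{\eta(r)+o(1)},\qquad \eta(r)=\min\Big(\frac{3r}4,\,1+\frac r2\Big).
$$
In particular, the Frisch--Parisi formula $d(\alpha)=\inf_{r>0}(1+r\alpha-\eta(r))$ holds for $1/2\le\alpha\le3/4$.
\end{corollary}

\begin{remark}
Some restriction on the approximating curves is needed to define the trajectory of a point, since general approximations can slide along the filament \cite{JS1}. We claim nothing about incommensurable sides or about exponents above $3/4$. For regular polygons, Theorem~\ref{T2} shows that such exponents can occur only at countably many times.
\end{remark}

These results are proved in Section~2. The main point is that near a time $p/q$ with $q$ large, all the angles are $O(q^{-1/2})$, whatever the initial angles were. The flow can then be linearized on small space-time boxes, although it is far from linear on the whole curve. Two further difficulties are the control of the tangential motion and a lower bound for the unknown amplitudes in (\ref{talbot}). In Section~3 we state and prove the convergence of the trajectories of regular polygons to $\phi$ (Theorem~\ref{T3}).

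Several tools are borrowed. The use of Galilean symmetry and uniqueness to obtain (\ref{talbot}) is the idea of \cite{HV1}, and goes back to \cite{KPV} for one Dirac mass. We use the Lax pair of \cite{ZS}, normalized at a point as in \cite{BM}, and Sym's formula \cite{Sy}. Uniqueness through Liouville's theorem is classical for Baker--Akhiezer functions \cite{Kr}. We also use Young's argument for Stieltjes sums \cite{Yo}, and the Cantor set from the proof of the Jarn\'ik--Besicovitch theorem \cite[\S10.3]{Fa}. That theorem states that
\begin{equation}\label{JB}
\dim_H\{\tau\notin\mathbb Q:\ \mu(\tau)\ge\mu\}=2/\mu,\qquad 2\le\mu\le\infty .
\end{equation}

\section{H\"older regularity of the trajectories}

All times are restricted to a bounded interval, which is fixed but arbitrary. Unless otherwise indicated, constants in upper bounds depend only on this interval, on $M$, and on a bound less than $\pi$ for the $|a_j|$. In particular they do not depend on $\nu$.

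\subsection{Preliminaries.}
We identify $v\in\R^3$ with a Hermitian matrix, and define $\sigma$ and $U$, by
$$
v=\begin{pmatrix}v_3&v_1+iv_2\\ v_1-iv_2&-v_3\end{pmatrix},\quad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
U(z)=\frac12\begin{pmatrix}0&z\\-\bar z&0\end{pmatrix}.
$$
Then $vv'=v\cdot v'-i\,v\times v'$. After a rigid motion, $X_0(x_*)=0$ and the frame at $x_*$ is the standard basis.

Take $\nu$ large and drop it from the notation. Let $u$ be the smooth periodic solution of (\ref{NLS}), with $A=0$, whose datum is the rounded filament function. For $k=\kappa+i\xi\in\C$ the system
\begin{equation}\label{lax}
\begin{aligned}
P_x&=(k\sigma+U(u))P,\qquad P(0,x_*,k)=\Id,\\
P_t&=\big(2ik(k\sigma+U(u))+U(iu_x)+\tfrac i4|u|^2\sigma\big)P
\end{aligned}
\end{equation}
is compatible. The matrix $F=P|_{k=0}$ lies in $SU(2)$, and $v\mapsto F^{-1}vF$ takes the standard basis to $(e_1,e_2,T)$. We have $X_t=2iF^{-1}U(u)F$, so $\Psi=F^{-1}P$ solves
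\begin{equation}\label{Psi}
\Psi_x=kT\Psi,\qquad \Psi_t=(kX_t+2ik^2T)\Psi .
\end{equation}
Thus $\Psi$ is entire of finite order in $k$, has determinant one, is unitary for imaginary $k$, and equals $\Id+kX+O(k^2)$. With $\Mo(k)=P(0,x_*+1,k)$,
\begin{equation}\label{per}
\Psi(t,x+1,k)=\Mo(0)^{-1}\Psi(t,x,k)\Mo(k).
\end{equation}
For a polygonal line, the first equation in (\ref{lax}) means that $P_x=k\sigma P$ on the sides and $P(x+)=e^{U(a)}P(x-)$ at a mass $a\delta_x$.

If $(f_1,f_2)$ solves the $x$-equation in (\ref{lax}) and $m=f_2/f_1$, then
\begin{equation}\label{ric}
m_x=-2km-\tfrac12(\bar u+um^2),\qquad (\log f_1)_x=k+\tfrac12um .
\end{equation}
Let $t=0$ and $\kappa>0$. Across the $j$-th corner, rounded or not, $\arctan|m|$ increases by at most $|a_j|/2$. Along the straight parts $|m|$ decays like $e^{-2\kappa x}$. Choose $r_0\in(0,1/2]$ with $\arctan r_0+\max|a_j|/2<\pi/2$. If $L$ is large and $\kappa\ge L$, the period map based at $x_*$ sends the disc $|m|\le r_0$ into $|m|\le r_0/2$. It therefore has a fixed point, holomorphic in $k$. The same argument applies backwards to $f_1/f_2$. We obtain holomorphic vectors $\psi_0^+=(1,m^+)$ and $\psi^-_0=(m^-,1)$, with $|m^\pm|\le1/2$, such that
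\begin{equation}\label{floq}
\Mo\psi_0^\pm=e^{\pm w}\psi_0^\pm,\qquad w=k+\frac12\int_0^1um\,dx,\qquad |w-k|\le C_0 .
\end{equation}
Here $C_0$ does not depend on $L$, and we take $L\ge 2C_0+1$.

As $\nu\to\infty$, these quantities converge to those of the polygon. For the polygon, a corner multiplies $f_1$ by $\cos(|a|/2)+O(|m|)$, and so
\begin{equation}\label{wlim}
w(k)=k-\mathcal I+O(e^{-2\kappa/M}).
\end{equation}

For $\kappa\ge L$ put $\gamma=\Re w$ and $\psi^\pm=\Psi\psi_0^\pm$. Define unit vectors $N^\pm$ by $N^\pm\cdot v=\langle v\psi^\pm,\psi^\pm\rangle/|\psi^\pm|^2$, and write $N=N^+$. From (\ref{Psi}),
\begin{equation}\label{Neq}
\begin{gathered}
\partial_x\log|\psi^\pm|=\kappa\,T\cdot N^\pm,\qquad \partial_t\log|\psi^\pm|=\kappa(X_t-4\xi T)\cdot N^\pm,\\
N_x=2\kappa\big(T-(T\cdot N)N\big)+2\xi\,T\times N .
\end{gathered}
\end{equation}
Integrating the first identity and using (\ref{per}), we get at every time
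\begin{equation}\label{mass}
\frac\kappa2\int_0^1|T\mp N^\pm|^2dx=\kappa\int_0^1(1\mp T\cdot N^\pm)\,dx=\kappa-\gamma\le C_0 .
\end{equation}

\begin{lemma}\label{key}
Let $\Theta=\Re\big(w(x-x_*)+2iw^2t\big)$. Then $C^{-1}\le|\psi^\pm|e^{\mp\Theta}\le C$ for all $\kappa\ge L$ and $\xi,x\in\R$.
\end{lemma}

\begin{proof}
The functions $\F^\pm=\log|\psi^\pm|\mp\Theta$ are periodic in $x$. By (\ref{mass}) their oscillation in $x$ is bounded, so they are bounded at $t=0$. The quantity
$$|\det(\psi^+,\psi^-)|=\tfrac12|\psi^+||\psi^-||N^+-N^-|$$
is independent of $(t,x)$ and comparable to $1$. By (\ref{mass}), at each time there is a point where $|N^+-N^-|\ge1$. Hence $|\F^++\F^-|\le C$.

We next check that $\F^+$ is bounded for each fixed $\nu$. If $|k|$ is large and $\kappa\ge L$, a contraction argument gives at each time a periodic solution $m=O_\nu(1/|k|)$ of (\ref{ric}). It corresponds to the growing Floquet solution $P\psi_0^+=(f_1,f_2)$, and the formula for $w$ in (\ref{floq}) holds at all times by continuity. By (\ref{lax}), an integration by parts and (\ref{ric}),
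$$
\frac d{dt}\int_0^1\log f_1\,dx=2iw^2-2i(w-k)^2+\frac i4\int_0^1(2|u|^2+u^2m^2)\,dx=2iw^2+O_\nu(1).
$$
This gives the boundedness. Both $\F^+$ and $\F^-$ are subharmonic in $k$, so the maximum principle yields, for each $(t,x)$,
\begin{equation}\label{max}
\sup_{\kappa\ge L}|\F^+|\le\sup_{\kappa=L}|\F^+|+C<\infty .
\end{equation}

Now let $k_1=L+i\xi$ and $k_2=4L+i\xi$, and set
$$
y_j=\gamma_j^{-1}\log|\psi^+(k_j)|=x-x_*-4t\Im w(k_j)+\gamma_j^{-1}\F^+(k_j).
$$
Since $X_t\times T=T_x$, (\ref{Neq}) gives
\begin{align*}
\frac d{dt}\int_0^1(y_1-y_2)\partial_xy_2\,dx&=\int_0^1(\partial_ty_1\partial_xy_2-\partial_xy_1\partial_ty_2)\,dx\\
&=\frac{\kappa_1\kappa_2}{\gamma_1\gamma_2}\int_0^1(N_1\times N_2)\cdot T_x\,dx .
\end{align*}
We integrate by parts. The terms with $\xi$ in $(N_1\times N_2)_x$ add up to $2\xi\,T\times(N_1\times N_2)$, which is orthogonal to $T$. The other terms are $O(L)$. So the derivative is bounded uniformly in $\xi$ and $\nu$.

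The function $y_1-y_2$ has bounded oscillation in $x$, while $\partial_xy_2$ is bounded and has mean one. Hence $y_1-y_2=O(1)$. Since $\Im(w(k_1)-w(k_2))=O(1)$ and $\gamma_1\le\gamma_2/3$, we obtain $|\F^+(k_1)|\le\frac13|\F^+(k_2)|+C$. Together with (\ref{max}), this proves the lemma.
\end{proof}

Fix $w$ and $\psi_0^\pm$, either for a rounded curve or for the polygon. Consider entire functions $\Phi$ of finite order, with values in $SL(2,\C)$, that are unitary on the imaginary axis. We call $\Phi$ {\it admissible at $(t,x)$} if $|\Phi\psi_0^\pm|\le Ce^{\pm\Theta}$ for $\kappa\ge L$.

\begin{lemma}\label{liou}
Let $\Phi$ and $\tilde\Phi$ be admissible at $(t,x)$ and $(\tilde t,\tilde x)$, and let $d=|x-\tilde x|+|t-\tilde t|^{1/2}$ range over a bounded set. Then $R=\tilde\Phi\Phi^{-1}$ satisfies $|R(k)|\le Ce^{Cd^2|k|^2}$ on $\C$. In particular, $R$ is constant if $d=0$.
\end{lemma}

\begin{proof}
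We have $R=(\tilde\Phi\psi^+_0,\tilde\Phi\psi_0^-)(\Phi\psi_0^+,\Phi\psi_0^-)^{-1}$. By Cramer's rule, $|R|\le Ce^{|\tilde\Theta-\Theta|}\le Ce^{C_1d^2|k|^2}$ for $\kappa\ge L$. Since $R(-\bar k)^*=R(k)^{-1}$, the same holds for $\kappa\le-L$. In the strip $|\kappa|\le L$ we apply the Phragm\'en--Lindel\"of principle to $e^{C_1d^2k^2}R(k)$.
\end{proof}

We also need some facts about $\theta$. Let $\tau=p/q$, and put $\tilde q=q$ for odd $q$ and $\tilde q=q/2$ for even $q$. By the evaluation of Gauss sums, $\theta(t)$ is a sum of masses of modulus $\tilde q^{-1/2}$, located at the points $x$ with
\begin{equation}\label{atoms}
\tilde qx-\tilde q^2p/q\in\Z .
\end{equation}
These points lie in $\frac1q\Z$, and $0$ is one of them if and only if $q\not\equiv2\pmod4$. For arbitrary times define
\begin{gather*}
W(t,x_0,\ell)=\sup_{0<\delta\le\ell}\frac1\delta\int_{|x-x_0|\le4\ell}\big|\theta(t)*\mathbf 1_{[-\delta/2,\delta/2]}\big|^2dx,\\
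B(\tau,h)=h^{1/2}+\sup_{p/q}\frac1{q(1+|\tau-p/q|/h)} .
\end{gather*}
Let $B_{x_0}$ be defined like $B$, using only the fractions for which $x_0$ satisfies (\ref{atoms}). Both change by a bounded factor when $\tau$ changes by $O(h)$. Since $|p/q-p'/q'|\ge1/(qq')$ for distinct fractions,
\begin{equation}\label{Bq}
B(\tau,h)\le C/q\qquad\text{if }h\le q^{-2}\text{ and }\tau=p/q+O(h).
\end{equation}

\begin{lemma}\label{weyl}
We have $W(t,x_0,\ell)\le CB(\tau,\ell^2)$ for $\ell<1$, and $W\le C\ell^2$ for $\ell\ge1$. If $x_0$ is rational, $B$ may be replaced by $B_{x_0}$, with $C$ depending on the denominator of $x_0$.
\end{lemma}

\begin{proof}
The case $\ell\ge1$ follows from Parseval's identity. Let $\ell<1$. Take an even Schwartz function $\chi\ge\mathbf 1_{[-4,4]}$ such that $\hat\chi(\zeta)=\int\chi(x)\ee(-x\zeta)dx$ is supported in $[-1,1]$. Expanding the square and applying Poisson's formula,
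\begin{multline*}
\frac1\delta\int\chi\Big(\frac{x-x_0}\ell\Big)\big|\theta(t)*\mathbf 1_{[-\delta/2,\delta/2]}\big|^2dx\\
=\ell\sum_{(d,b)\in\Z^2}\ee\Big(dx_0-\frac{db}2\Big)\,\hat\chi(\ell d)\int_{2|y|\le1-|2d\tau-b|/\delta}\ee(\delta dy)\,dy .
\end{multline*}
Each term of the sum is bounded. Only the lattice points of the parallelogram $|d|\le1/\ell$, $|2d\tau-b|\le\ell$ contribute, and its area is $4$. If these points are not collinear, there are at most ten of them by Pick's formula, and the total is $O(\ell)$. The same bound holds if the origin is the only one.

Otherwise they are the multiples $j(\tilde q,2\tilde qp/q)$ for some fraction $p/q$. Their number is at most $1+C\min\big(\frac1{q\ell},\frac{\ell}{q|\tau-p/q|}\big)$, which gives the bound with $B$.

Since $j^2\equiv j\pmod2$, the first factor of the $j$-th term is $\ee(\tilde qx_0-\tilde q^2p/q)^j$. The product of the other two has bounded variation in $j$. If $x_0$ is rational and does not satisfy (\ref{atoms}), summation by parts shows that the total is $O(\ell)$.
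\end{proof}

\subsection{Proof of Proposition~\ref{P}}
By Lemma~\ref{key}, $\Psi^\nu(t,x,\cdot)$ is admissible at $(t,x)$ with uniform constants. By Lemma~\ref{liou}, the $\Psi^\nu$ are locally uniformly bounded. The same lemma and the Schwarz lemma give
\begin{equation}\label{schwarz}
|\Psi^\nu(\tilde t,\tilde x,k)\Psi^\nu(t,x,k)^{-1}-\Id|\le Cd|k|\qquad\text{for }d|k|\le1,
\end{equation}
so they are equicontinuous. Every limit is admissible for the polygon and equals $\Id$ at $k=0$. By Lemma~\ref{liou} there is only one such function $\Psi(t,x,\cdot)$. Hence $X^\nu\to X=\partial_k\Psi|_{k=0}$, independently of the rounding.

Since $N^\nu$ converges for each $k$, (\ref{mass}) shows that $T^\nu(t)$ converges in $L^2_{\rm loc}$. Thus $|T|=1$. Moreover (\ref{per}), (\ref{mass}), Lemma~\ref{key} and the $x$-equations in (\ref{Psi}) and (\ref{Neq}) hold in the limit. From (\ref{schwarz}) we get
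\begin{equation}\label{holder}
\begin{gathered}
|X(t,x)-X(t',x)|\le C|t-t'|^{1/2},\\
|N(t,x,k)-N(t',x,k)|\le C|k||t-t'|^{1/2},\\
\|T(t)-T(t')\|_{L^2(0,1)}\le C|t-t'|^{1/6}.
\end{gathered}
\end{equation}
The last bound follows from the second and (\ref{mass}), with $k=L+|t-t'|^{-1/3}$. From now on all quantities refer to the limit.

\smallskip
\noindent{\it Galilean symmetry.} For $n\in\Z$ let $k_n=i\pi nM$ and $D_n=e^{k_nx_*\sigma}$. At the corners of $X_0$ we have $e^{k_nx\sigma}=\pm\Id$. Hence $P(0,x,k+k_n)D_n=e^{k_nx\sigma}P(0,x,k)$. Together with (\ref{wlim}), this gives
$$w(k+k_n)=w(k)+k_n,\qquad D_n\psi_0^\pm(k)=e^{\pm k_nx_*}\psi_0^\pm(k+k_n).$$
Since
\begin{equation}\label{square}
2i(w+k_n)^2t=2iw^2t-2nM\tau w-i\pi n^2M^2\tau,
\end{equation}
the function $\Psi(t,x,k+k_n)D_n$ is admissible at $(t,x-2nM\tau)$. By Lemma~\ref{liou} and (\ref{per}), for each $l\in\Z$ there is $G=G(t,x)\in SU(2)$ such that
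\begin{equation}\label{gal}
\Psi(t,x,k+k_n)D_n\Mo(k)^l=G\,\Psi(t,x',k),\qquad x'=x-2nM\tau+l .
\end{equation}
Differentiating in $x$ and comparing powers of $k$, we find that almost everywhere
\begin{equation}\label{G}
G_x=k_nT(t,x)G,\qquad T(t,x)G=G\,T(t,x').
\end{equation}

\smallskip
\noindent{\it Rational times.} We first note that the curve cannot go back and forth along a line. Indeed, if $T(t,\cdot)$ is parallel to a fixed vector on $[a,b]$, then $\Psi(b)\Psi(a)^{-1}=e^{k(X(b)-X(a))}$. Letting $k\to+\infty$ in Lemma~\ref{key} gives $|X(b)-X(a)|=b-a$.

Let $\tau=p/q$, $n=q$ and $l=2Mp$, so that $x'=x$. Write $G=g_0+i\mathbf g$ with $g_0\in\R$ and $\mathbf g\in\R^3$. By (\ref{G}), $T$ and $\mathbf g_x$ are parallel to $\mathbf g$ where $\mathbf g\neq0$. So $T$ is constant on each component of $\{G\ne\pm\Id\}$, and each component has length $1/(qM)$. The set $\{G=\pm\Id\}$ has measure zero, because $G_x\ne0$ almost everywhere. Hence $X(t,\cdot)$ is a polygonal line, and its angles are less than $\pi$.

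Let $F$ be the matrix of a parallel frame of this line, and let $u^t$ be its filament function. Put $P=F\Psi$ and $P\psi_0^+=(f_1,f_2)$. On each side $m=f_2/f_1$ is a multiple of $e^{-2kx}$, and $T\cdot N=(1-|m|^2)/(1+|m|^2)$. By (\ref{mass}), $m(x-)\to0$ for each $x$ as $\kappa\to\infty$, uniformly in $\xi$. Arguing in the same way for $\psi^-$, we have
\begin{equation}\label{Nlim}
N^+(t,x,k)\to T(t,x-),\qquad N^-(t,x,k)\to-T(t,x+).
\end{equation}
A corner of angle $\rho$ therefore multiplies $f_1$ by $\cos(\rho/2)+o(1)$. Comparing the growth of $|f_1|$ over a period with (\ref{wlim}) gives (\ref{cons}).

Now let $n$ and $l$ be arbitrary, and suppose that $x$ and $x'$ are not corners. By (\ref{G}), $F(x)GF(x')^{-1}$ commutes with $\sigma$, so it equals $e^{i\vartheta(x)\sigma}$ for some real $\vartheta(x)$. Applying (\ref{gal}) to $\psi_0^+(k)$,
$$
e^{i\vartheta(x)}=e^{k_nx_*+lw}\,\frac{f_1(x,k+k_n)}{f_1(x,k)}\,\frac{f_1(x,k)}{f_1(x',k)} .
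$$
Let $k\to+\infty$ along the real axis. The argument of the last quotient tends to $0$, and so does $\Im w$. By Lemma~\ref{key}, $f_1(x,k)=\exp(w(x-x_*)+2iw^2t+E(k))$, where $E$ is holomorphic with bounded real part in a right half-plane. Thus $E(k+k_n)-E(k)\to0$, and (\ref{square}) gives $\vartheta(x)=\pi nMx-\pi n^2M^2\tau$ modulo $2\pi$.

Multiplying (\ref{gal}) by $F(x)$ and comparing the jumps of both sides, we obtain
$$u^t(x)=\ee(nMx-n^2M^2\tau)\,u^t(x-2nM\tau+l).$$
So $u^t$ is $1$-periodic, and its Fourier coefficients $c_j$ are such that $\ee(j^2\tau)c_j$ is $M$-periodic in $j$. This is (\ref{talbot}). \qed

\smallskip
We record two consequences. Both $\sum\rho^2$ and $\sum|A_j|^2$ equal the mean value of $|c_j|^2$. So by (\ref{cons}) there is $c_0>0$, depending only on $\mathcal I$, with
\begin{equation}\label{A}
c_0\le\sum_j|A_j(t)|^2\le8\mathcal I .
\end{equation}
Also, at $\tau=p/q$ the corners lie in $\frac1{qM}\Z$, and their angles are $O(q^{-1/2})$.

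\subsection{Local linearization.}
In this subsection $x_0$ is any point. At a rational time we take $T$ to be right-continuous, and we put
$$\beta(t,x_0,\ell)=\sum_j|A_j(t)|\,W(t,x_0-j/M,\ell)^{1/2}.$$
The $2$-variation of a function $f$ is the supremum of $(\sum|f(x_{i+1})-f(x_i)|^2)^{1/2}$ over increasing sequences.

\begin{lemma}\label{static}
Let $\tau=p/q$, $\Lambda\ge\log(3+q\ell)$ and $\beta\ge\beta(t,x_0,\ell)$. Assume that $\Lambda^2\beta\le c$, for a small constant $c$. Then the $2$-variation of $T(t)$ on $I=[x_0-2\ell,x_0+2\ell]$ is $O(\Lambda\beta)$. Moreover, there is a linear isometry $\iota:\C\to\R^3$ such that
$$T(t,x')-T(t,x)=\iota\big(u^t((x,x'])\big)+O(\Lambda^3\beta^2)\qquad\text{for }x<x'\text{ in }I.$$
\end{lemma}

\begin{proof}
Let $\omega(J)$ be the supremum of $\sum|u^t(J_i)|^2$ over families of disjoint subintervals of $J$. It is superadditive.

Take nested dyadic grids of mesh $\ell,\ell/2,\dots$, and stop at the first mesh below $1/(qM)$. There are $O(\Lambda)$ generations. Any disjoint subintervals of $I$ can be replaced, without changing the corners they contain, by disjoint unions of cells, each union using $O(1)$ cells of each generation. Hence
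$$\omega(I)^{1/2}\le C\sum_{\text{generations}}\Big(\sum_{\text{cells }J\text{ meeting }I}|u^t(J)|^2\Big)^{1/2}.$$
Averaging over translations of the grids turns the inner sums into the integrals that define $W$. Thus $\omega(I)^{1/2}\le C\Lambda\beta$.

For $J=(x,x']\subset I$ let $H_J=F(x')F(x)^{-1}$ and $E_J=H_J-\Id-U(u^t(J))$. We claim that if $J$ has at most $2^j$ corners and $j\le C\Lambda$, then
$$|E_J|\le(j+1)\,\omega(J),\qquad |H_J-\Id|\le\omega(J)^{1/2}.$$
The second bound follows from the first, since $\Lambda^2\beta$ is small. The first is clear for $j=0$. For the inductive step, split $J$ into $J_1$ and $J_2$, each with at most $2^{j-1}$ corners, and use
$$E_J=E_{J_1}+E_{J_2}+(H_{J_2}-\Id)(H_{J_1}-\Id).$$
The lemma follows from the claim and from $T=F^{-1}\sigma F$, with $\iota(z)=(\Re z)e_1+(\Im z)e_2$ taken at a fixed point of $I$.
\end{proof}

We now turn to the dynamics. Let $\Gamma(s,x)=(4\pi s)^{-1/2}e^{-x^2/4s}$ for $\Re s>0$.

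\begin{lemma}\label{dyn}
Let $\varepsilon>0$ be small, $\Lambda=\log(1/\varepsilon)$ and $\varepsilon\le\sqrt h\le\ell\le1/\varepsilon$. Assume that $\beta(t,x_0,\ell)\le\beta$ at all rational times in $[t_0,t_0+h]$, where $\varepsilon\le\beta\le c\Lambda^{-2}$ and $c$ is a small constant. Let $\vv$ be the direction of $X(t_0,x_0+\ell)-X(t_0,x_0-\ell)$. Then for $t\in[t_0,t_0+h]$ and $|x-x_0|\le\ell$,
\begin{gather}
|X(t,x)-X(t,x_0)-(x-x_0)\vv|\le C\Lambda\beta|x-x_0|+\varepsilon^{10},\label{d1}\\
|X(t,x_0)-X(t_0,x_0)|\le C\Lambda\beta\ell .\label{d2}
\end{gather}
Let $z$ be the projection of $X-X(t_0,x_0)$ on the plane $\vv^\perp$, identified with $\C$ so that $\vv\times$ is multiplication by $i$. If $\ell=S^2\sqrt h$ with $S\ge\Lambda$, then
\begin{multline}\label{d3}
\int\Gamma(hS^{-2},x-x_0)\,z(t_0+h,x)\,dx\\
=\int\Gamma(hS^{-2}+ih,x-x_0)\,z(t_0,x)\,dx+O(\Lambda^3\beta^2S^2\sqrt h).
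\end{multline}
\end{lemma}

\begin{proof}
By (\ref{per}) we may assume $0\le x_0\le1$. Let $g(t,x)$ be smooth and supported in $|x-x_0|\le\ell$, with $\|g\|_{C^2}\le\varepsilon^{-20}$. Let $t_1\in[t_0,t_0+h]$.

\smallskip
\noindent{\it Step 1: a weak form of (\ref{LIA}).} Take the real parameter $k=K=\varepsilon^{-100}$, and put $y=x_*+\gamma^{-1}\log|\psi^+|$. For the smooth solutions, (\ref{Neq}) gives
$$X_ty_x-Ty_t=\frac K\gamma\,N\times(X_t\times T)=\frac K\gamma\,N\times T_x .$$
Therefore
$$
\frac d{dt}\int g(t,y)Xy_x\,dx=\int g_t(t,y)Xy_x\,dx-\frac K\gamma\int\big(g(t,y)N\big)_x\times T\,dx .
$$
By (\ref{Neq}), no derivative of $T$ appears here. So this identity, integrated in time, passes to the limit $\nu\to\infty$. In the limit, $y=x+O(1/K)$ by Lemma~\ref{key} and (\ref{wlim}). Also, $\|y_x-1\|_{L^1(0,1)}\le C/K$ and $\|N_x\|_{L^1(0,1)}\le CK^{1/2}$ by (\ref{mass}). Replacing $y$ by $x$ and $K/\gamma$ by $1$ thus costs $O(K^{-1/2}\varepsilon^{-2}\|g\|_{C^2})$, and
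\begin{equation}\label{weak}
\Big[\int gX\,dx\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int\big(g_tX-(gN)_x\times T\big)\,dx\,dt+O(\varepsilon^{10}).
\end{equation}

\smallskip
\noindent{\it Step 2: the nonlinear term.} To each $t$ we assign a rational time $t'\in[t_0,t_0+h]$, from a fixed grid, with denominator $O(K^{20})$ and $|t-t'|\le K^{-20}$. By (\ref{holder}) and (\ref{Neq}), we may replace $t$ by $t'$ in $X$, $T$ and $N$ in (\ref{weak}), at a cost $O(\varepsilon^{10})$. Lemma~\ref{static} applies at time $t'$. Put $\vv(t)=T(t',x_0)$. Then $|T(t')-\vv(t)|\le C\Lambda\beta$ on $I$, and (\ref{d1}) holds with $\vv(t)$ in place of $\vv$.

We now work at time $t'$. By (\ref{mass}), $|N-\vv(t)|\le1/10$ at some point of $[x_0-2\ell,x_0-\frac32\ell]$. The equation for $N$ keeps it in this cap up to the right end of $I$. For unit vectors,
$$
\big((T\cdot N)N-(T\cdot\tilde N)\tilde N\big)\cdot(N-\tilde N)=\tfrac12\,T\cdot(N+\tilde N)\,|N-\tilde N|^2 ,
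$$
so the equation contracts distances in the cap at rate at least $K$. Comparing two translates of $N$, we get for $|x-x_0|,|x'-x_0|\le\ell$
$$
|N(x')-N(x)|\le2K\int_0^{\ell/2}e^{-Ks}|T(x'-s)-T(x-s)|\,ds+e^{-K\ell/2}.
$$
By Minkowski's inequality, the $2$-variation of $N$ along the $O(K^{21})$ corners $x_l$ of $[x_0-\ell,x_0+\ell]$ is $O(\Lambda\beta)$. Comparing $N$ with the constant $\vv(t)$ gives in the same way $|N-\vv(t)|\le C\Lambda\beta$ there.

Let $\Delta_l$ be the jump of $T$ at $x_l$. For any block of consecutive corners,
$$\sum_l(N(x_l)-\vv(t))\times\Delta_l=O(\Lambda^3\beta^2).$$
To see this, replace $\vv(t)$ by the value of $N$ at the first corner, and halve the block repeatedly. Each halving produces the product of an increment of $N$ and an increment of $T$. By the Cauchy--Schwarz inequality, each of the $O(\Lambda)$ generations contributes $O(\Lambda^2\beta^2)$.

Since $-\int(gN)_x\times T\,dx=\sum g(x_l)N(x_l)\times\Delta_l$, summation by parts turns (\ref{weak}) into
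\begin{multline}\label{weak2}
\Big[\int gX\,dx\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int\big(g_tX-g_x\,\vv(t)\times T(t')\big)\,dx\,dt\\
+O\big(\Lambda^3\beta^2\|g_x\|_{L^1_{t,x}}+\varepsilon^{10}\big).
\end{multline}

\smallskip
\noindent{\it Step 3: conclusion.} Let $|x_1-x_0|\le\ell/2$. Take for $g$ a time-independent bump of integral one and radius $\ell/2$, even about $x_1$. Then $\int gX\,dx=X(t,x_1)+O(\Lambda\beta\ell)$, and the right-hand side of (\ref{weak2}) is $O(\Lambda\beta h/\ell+\varepsilon^{10})$. Hence $|X(t,x_1)-X(t_0,x_1)|\le C\Lambda\beta\ell$. This proves (\ref{d2}). It also gives $|\vv(t)-\vv|\le C\Lambda\beta$, and so (\ref{d1}).

Since $|\int g_xT(t')dx|\le C\Lambda\beta\|g_x\|_{L^1_x}$, we may now replace $\vv(t)\times T(t')$ by $\vv\times T(t)$ in (\ref{weak2}). Projecting on $\vv^\perp$, we obtain for complex $g$
$$
\Big[\int gz\,dx\Big]_{t_0}^{t_0+h}=\iint(g_t+ig_{xx})z\,dx\,dt+O\big(\Lambda^3\beta^2\|g_x\|_{L^1_{t,x}}+\varepsilon^{10}\big).
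$$
Take $g=\Gamma(hS^{-2}+i(t_0+h-t),x-x_0)$, cut off smoothly in $\ell/2\le|x-x_0|\le\ell$. The Gaussian solves $g_t+ig_{xx}=0$. The cutoff produces errors $O(\varepsilon^{-C}e^{-S^2/32})=O(\varepsilon^{10})$. Finally $\|g_x\|_{L^1_{t,x}}\le CS^2\sqrt h$, and (\ref{d3}) follows.
\end{proof}

Apply (\ref{d2}) with $\varepsilon=\ell=|h|^{1/2}$ and $\beta=CB(\tau,|h|)^{1/2}$, which is allowed by Lemma~\ref{weyl} and (\ref{A}). When $\beta>c\Lambda^{-2}$, use (\ref{holder}) instead. We obtain, for all $t$, all $x$ and all small $h$,
\begin{equation}\label{upper}
|X(t+h,x)-X(t,x)|\le C\log^2(1/|h|)\,\big(|h|\,B(\tau,|h|)\big)^{1/2}.
\end{equation}
If $M=1$ and $x=0$, this holds with $B_0$ in place of $B$. The next lemma gives the matching lower bounds.

\begin{lemma}\label{corner}
Let $2\pi t_0=p/q$, and let $X(t_0,\cdot)$ have a corner of angle $\rho>0$ at $x_0$.
\begin{itemize}
\item[{\it i)}] We have $\liminf_{h\to0^+}h^{-1/2}|X(t_0+h,x_0)-X(t_0,x_0)|>0$.
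\item[{\it ii)}] Fix $\mu_0>2$. Let $z$ be the component of $X-X(t_0,x_0)$ orthogonal to $T(t_0,x_0-)+T(t_0,x_0+)$. If $q$ is large and $q^{-\mu_0}\le h\le q^{-2}\log^{-50}q$, then
$$|z(t_0+h,x_0)|=\sqrt{h/\pi}\,\big(\rho+O_{\mu_0}(q^{-1/2}\log^{-9}q)\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
{\it i)} By Lemma~\ref{liou}, the functions $\Psi(t_0+h,x_0,k/\sqrt h)\Psi(t_0,x_0,k/\sqrt h)^{-1}$ are bounded by $Ce^{C|k|^2}$. Their derivative at $k=0$ is $h^{-1/2}(X(t_0+h,x_0)-X(t_0,x_0))$. So it suffices to show that $R'(0)\ne0$ for every limit $R$ as $h\to0^+$.

Let $v^\pm\in\C^2$ be unit vectors with $T(t_0,x_0-)v^+=v^+$ and $T(t_0,x_0+)v^-=-v^-$. They are independent because $\rho<\pi$, and they are not orthogonal because $\rho>0$. By Lemma~\ref{key} and (\ref{Nlim}), the matrix $Y=(Rv^+,Rv^-)e^{-2ik^2\sigma}$ is bounded for $\kappa>0$. Its determinant is a nonzero constant, so
$$R'R^{-1}=Y'Y^{-1}+4ikY\sigma Y^{-1}=O(|k|)\qquad\text{for }\kappa\ge1 .$$
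By reflection and the Phragm\'en--Lindel\"of principle, $R'R^{-1}=R'(0)+2k\mathbf b$ for a constant matrix $\mathbf b$.

If $R'(0)=0$, then $R=e^{k^2\mathbf b}$, with $\mathbf b$ anti-Hermitian and traceless. Since $Rv^\pm\to0$ along $\arg k=\pm\pi/4$, the vectors $v^\pm$ are eigenvectors of $\mathbf b$ for different eigenvalues. Hence they are orthogonal, a contradiction.

{\it ii)} Use Lemma~\ref{dyn} with $\varepsilon=\sqrt h$, $S=\log^{10}q$ and $\ell=S^2\sqrt h=o(1/q)$. By (\ref{Bq}) we may take $\beta=Cq^{-1/2}$. The only corner within $\ell$ of $x_0$ is $x_0$ itself. Hence $\vv$ has the direction in the statement, and $z(t_0,x)=\sin(\rho/2)|x-x_0|$ there, up to a unimodular constant. The region $|x-x_0|>\ell$ contributes $O(\varepsilon^{10})$ to (\ref{d3}).

By (\ref{d1}), the left-hand side of (\ref{d3}) is $z(t_0+h,x_0)+O(\Lambda\beta\sqrt h/S)$. The result follows from $\int\Gamma(s,x)|x|\,dx=2\sqrt{s/\pi}$ and $\rho=O(q^{-1/2})$.
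\end{proof}

It remains to find many rational times at which a given corner reappears. Shifting the parameter, we take this corner to be $x_0=0$, so that $a_0\ne0$. Let $\tau=p/q$ with $q>2M$ prime. By (\ref{atoms}), only the term $j=0$ of (\ref{talbot}) has a mass at $0$. So the angle at $0$ is
\begin{equation}\label{angle}
\rho=|A_0(t)|\,q^{-1/2}.
\end{equation}

\begin{lemma}\label{persist}
Let $a_0\ne0$, and let $q$ be a large prime.
\begin{itemize}
\item[{\it i)}] If $\tau=1/q$, then $|A_0(t)|\ge c\log^{-2}q$.
\item[{\it ii)}] Let $2\pi t=p/q$ and $2\pi t'=p'/q'$, with $\log q'\le\log^2q$ and $|t-t'|\le q^{-2}\log^{-20}q$. Then $\big||A_0(t')|-|A_0(t)|\big|\le C\log^{-8}q$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it i)} Let $\ell=\lambda q^{-1/2}$, where $\lambda$ is a large constant depending on $a_0$. For $1\le j<M$, integers do not occur in the supremum defining $B_{-j/M}(\tau,\ell^2)$. Every other fraction $p'/q'$ has $q'\ge q/2$ or $|q'\tau-p'|\ge1/2$. So Lemma~\ref{weyl} gives $W(t,-j/M,\ell)\le C\ell$, and $\beta(t,0,\ell)\le C|A_0(t)|+C\ell^{1/2}$.

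Suppose that $|A_0(t)|\le c\log^{-2}q$ with $c$ small. Then Lemma~\ref{static} applies and gives
$$|X(t,\ell)+X(t,-\ell)-2X(t,0)|\le C\ell/\log q .$$
At time $0$ the left-hand side equals $2\ell\sin(|a_0|/2)$. By (\ref{holder}) it changes by at most $C\ell/\lambda$ between the times $0$ and $t$. This is a contradiction for large $\lambda$ and $q$.

{\it ii)} Let $\ell=1/(2qM)$, and let $\chi$ be a bump at scale $\ell$, supported in $[-\ell,\ell]$, with $\chi(0)=1$. Put $Z(s)=\int\chi''(x)X(s,x)\,dx$. By (\ref{angle}), $|Z(t)|=2\sin(\rho/2)=|A_0(t)|q^{-1/2}+O(q^{-3/2})$. By (\ref{upper}) and (\ref{Bq}),
$$|Z(t')-Z(t)|\le Cq^{-1/2}\log^{-8}q .$$
Lemma~\ref{static} at time $t'$, with $\beta=Cq^{-1/2}$ and $\Lambda=2\log^2q$, gives
$$|Z(t')|=\Big|\int\chi\,du^{t'}\Big|+O(q^{-1}\log^6q).$$
Finally, $\theta(t')=e^{i(t'-t)\partial_x^2}\theta(t)$, and $|e^{i(t'-t)\partial_x^2}\chi-\chi|\le Cq^2|t-t'|(1+q|x|)^{-2}$. Summing over the masses of $\theta(t,\cdot-j/M)$, we get
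$$\Big|\int\chi\,du^{t'}\Big|=q^{-1/2}\big(|A_0(t')|+O(\log^{-20}q)\big).$$
These four relations prove {\it ii)}.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
We take $x_0=0$. By (\ref{holder}) and Lemma~\ref{corner}~{\it i)}, $\alpha(t)\ge1/2=\alpha(0)$.

If $\tau$ is irrational and $\mu>\mu(\tau)$, then for all fractions
$$q(1+|\tau-p/q|/h)\ge q+cq^{1-\mu}/h\ge c'h^{-1/\mu}.$$
So (\ref{upper}) gives
\begin{equation}\label{alow}
\alpha(t)\ge\frac12+\frac1{2\mu(\tau)} .
\end{equation}
Write $\alpha=\frac12+\frac1{2\mu}$, so that $2/\mu=4\alpha-2$. By (\ref{alow}) and (\ref{JB}), the set $\{\alpha(t)=\alpha\}$ has dimension at most $2/\mu$. It remains to prove the opposite inequality for $2\le\mu<\infty$.

Let $Q_1$ be a large prime, and put
$$\log Q_{n+1}=(\log Q_n)^{3/2},\qquad h_n=Q_n^{-\mu}\log^{-60}Q_n .$$
We construct a Cantor set $\mathcal C$ of values of $\tau$. An interval of generation $n$ has the form $[p/q+h_n,p/q+2h_n]$, with $q$ a prime in $[Q_n,2Q_n]$. We call $p/q$ its {\it base}. The first generation has the single base $1/Q_1$.

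By Chebyshev's bound for primes, the left half of an interval of generation $n-1$ contains at least
$$b_n=\lfloor c\,h_{n-1}Q_n^2/\log Q_n\rfloor=Q_n^{2-o(1)}$$
fractions with prime denominator in $[Q_n,2Q_n]$. We select $b_n$ of them as bases of generation $n$. They are at least $1/(4Q_n^2)$ apart. Let $\mathcal C$ be the intersection of all generations. For large $Q_1$ it lies in $[0,2\pi t_*]$.

By Lemma~\ref{persist}, at every base
$$|A_0|\ge c\log^{-2}Q_1-C\sum_{n\ge1}\log^{-8}Q_n\ge\frac c2\log^{-2}Q_1 .$$
Let $\tau\in\mathcal C$, and let $2\pi t_n$ be the base of its interval of generation $n$. By (\ref{angle}) and Lemma~\ref{corner}~{\it ii)},
$$|X(t,0)-X(t_n,0)|\ge c_1(h_n/Q_n)^{1/2}$$
for large $n$, with $c_1>0$ independent of $n$. Hence $\alpha(t)\le\alpha$ on $\mathcal C$.

Let $\mathfrak m$ be the probability measure on $\mathcal C$ that gives mass $m_n=(b_2\cdots b_n)^{-1}$ to each interval of generation $n$. Then $m_n\le h_n^{2/\mu-o(1)}$. If $J$ is an interval of length $r\in[h_n,h_{n-1})$,
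$$
\mathfrak m(J)\le C(1+rQ_n^2)m_n\le Cm_n+Cr\,\frac{m_{n-1}}{h_{n-1}}\log Q_n\le r^{2/\mu-o(1)} .
$$
So $\mathfrak m$ vanishes on sets of dimension less than $2/\mu$. By (\ref{JB}), $\mathfrak m$-almost every $\tau$ is irrational with $\mu(\tau)\le\mu$. For these, (\ref{alow}) gives $\alpha(t)=\alpha$. A set of full $\mathfrak m$-measure has dimension at least $2/\mu$, and the theorem is proved. \qed

\subsection{Proof of Theorem~\ref{T2}}
Here $M=1$, and we take $x_0=0$. By (\ref{talbot}), (\ref{atoms}) and (\ref{A}), at every $\tau=p/q$ with $q\not\equiv2\pmod4$ there is a corner at $0$ with angle comparable to $q^{-1/2}$. The statement on rational times follows from (\ref{holder}) and Lemma~\ref{corner}~{\it i)}.

Let $\tau$ be irrational. Of two consecutive convergents, one has odd denominator. So $|\tau-p/q|\le q^{-2}$ for infinitely many odd $q$, and $\mu^*(\tau)\ge2$. Using (\ref{upper}) with $B_0$, the proof of (\ref{alow}) gives $\alpha(t)\ge\frac12+\frac1{2\mu^*(\tau)}$.

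Conversely, let $\mu\ge2$, and suppose that $|\tau-p/q|\le q^{-\mu}$ for infinitely many $p/q$ with $q\not\equiv2\pmod4$. Put $2\pi t_0=p/q$ and $h=q^{-\mu}\log^{-50}q$. By Lemma~\ref{corner}~{\it ii)}, one of the points $X(t_0,0)$ and $X(t_0+h,0)$ is at distance at least $q^{-(\mu+1)/2-o(1)}$ from $X(t,0)$. Both times are within $2q^{-\mu}$ of $t$. Hence $\alpha(t)\le\frac12+\frac1{2\mu}$, and (\ref{exact}) follows. \qed

\subsection{Proof of Corollary~\ref{C}}
Let $x_0=0$, and denote the integral by $S_r(h)$. Denominators above $h^{-1/2}$ contribute at most $h^{1/2}$ to $B$. Therefore
$$\int_0^{t_*}B(\tau,h)^2dt\le Ch+C\sum_{q\le h^{-1/2}}q\cdot q^{-2}h\le Ch\log(1/h).$$
By (\ref{upper}), $S_4(h)\le h^{3-o(1)}$. The upper bound for $S_r$ follows from H\"older's inequality if $r<4$, and from (\ref{holder}) if $r>4$.

By Lemma~\ref{corner}~{\it i)} and (\ref{holder}), $|X(t+h,0)-X(t,0)|\ge c\sqrt h$ for $0\le t\le c'h$. Hence $S_r(h)\ge c_rh^{1+r/2}$.

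For the other lower bound, define $Q$ by $h=Q^{-2}\log^{-60}Q$. Choose a prime $Q_1$ with $\log Q_1=(\log Q)^{2/3}+O(1)$. There are $Q^{2-o(1)}$ fractions $2\pi t_0=p/q$ within $Q_1^{-3}$ of $1/Q_1$, with $q$ a prime in $[Q,2Q]$. By Lemma~\ref{persist}, $|A_0(t_0)|\ge c\log^{-2}Q$ for each of them. For $s\in[h,2h]$, apply Lemma~\ref{corner}~{\it ii)} with the increments $s$ and $s+h$. This gives
$$|X(t_0+s+h,0)-X(t_0+s,0)|\ge c\,(h/Q)^{1/2}\log^{-2}Q=h^{3/4+o(1)}.$$
The intervals $[t_0+h,t_0+2h]$ are disjoint, and their total length is $h^{o(1)}$. Hence $S_r(h)\ge h^{3r/4+o(1)}$.

Finally, for $1/2\le\alpha\le3/4$ the function $1+r\alpha-\eta(r)$ attains its minimum at $r=4$, where it equals $4\alpha-2$. \qed

\section{The limit of many sides and Riemann's function}

Let $X_n$ be the evolution of the regular $n$-gon with unit sides and a corner at $x=0$. Let $\vv$ and $\mathbf n$ be the directions of $T(0,0+)+T(0,0-)$ and $T(0,0+)-T(0,0-)$, respectively. We identify $\vv^\perp$ with $\C$ by $\mathbf n=1$ and $\vv\times\mathbf n=i$. The following result is the convergence observed in \cite{HV1}. Its analogue for open polygonal lines is in \cite{BV3}.

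\begin{theorem}\label{T3}
The vector $X_n(t,0)-X_n(0,0)$ lies in $\vv^\perp$. For every $t_*>0$ there is $C$ such that, for all $n\ge3$,
$$
\sup_{0\le t\le t_*}\Big|\frac n{2\pi}\big(X_n(t,0)-X_n(0,0)\big)-\phi(t)\Big|\le Cn^{-1/8}.
$$
\end{theorem}

\begin{proof}
Reflection in the plane $X_n(0,0)+\vv^\perp$, combined with $x\mapsto-x$, preserves both (\ref{LIA}) and the polygon. Using an even rounding, we obtain the first assertion.

Put $\rho=2\pi/n$, which we may assume to be small. The constants in (\ref{holder}) and Lemma~\ref{dyn} do not depend on $n$. By (\ref{A}) and Lemma~\ref{weyl}, $\beta(t,0,\ell)\le C\rho(1+\ell)$.

Let $z_0$ be the even function with $z_0(0)=0$ and $z_0''=\sum_j\delta_j$. Integrating the heat equation in $s$ gives
$$
\Phi(s):=\int\Gamma(s,x)z_0(x)\,dx=s+\sum_{j\ne0}\frac{1-e^{-4\pi^2j^2s}}{4\pi^2j^2} .
$$
The right-hand side is $\frac12$-H\"older on bounded subsets of $\Re s\ge0$, and $\Phi(it)=\phi(t)$. For $t\le\rho^4$ the estimate now follows from (\ref{holder}).

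Let $\rho^4\le h\le t_*$, and put $t_0=x_0=0$, $\varepsilon=\rho^2$ and $S=\rho^{-1/7}$. We apply Lemma~\ref{dyn} twice. By symmetry, the direction in that lemma is $\vv$ both times. With $\ell=S^2\sqrt h$ and $\beta=C\rho S^2$, we obtain (\ref{d3}) with an error $O(\Lambda^3\rho^2S^6)$. With $\ell=\sqrt h$ and $\beta=C\rho$, (\ref{d1}) shows that the left-hand side of (\ref{d3}) is $z(h,0)+O(\Lambda\rho/S)$.

At time $0$ we have $z_x=\sin((j+\frac12)\rho)$ on $(j,j+1)$. Hence $z(0,x)=\rho z_0(x)+O(\rho^3(1+|x|)^4)$. The integral on the right-hand side of (\ref{d3}) is therefore
$$\rho\,\Phi(hS^{-2}+ih)+O(\rho^3S^5)=\rho\,\phi(h)+O(\rho/S).$$
Collecting the errors, $z(h,0)=\rho\,\phi(h)+O(\rho^{8/7}\log^3(1/\rho))$. This proves the theorem.
\end{proof}

\begin{thebibliography}{BENV}
\bibitem[BENV]{BENV} V. Banica, D. Eceizabarrena, A. R. Nahmod and L. Vega, {\it Multifractality and intermittency in the limit evolution of polygonal vortex filaments}, Math. Ann. 391 (2025).
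\bibitem[BV1]{BV1} V. Banica and L. Vega, {\it On the stability of a singular vortex dynamics}, Comm. Math. Phys. 286 (2009).
\bibitem[BV2]{BV2} V. Banica and L. Vega, {\it Evolution of polygonal lines by the binormal flow}, Ann. PDE 6 (2020).
\bibitem[BV3]{BV3} V. Banica and L. Vega, {\it Riemann's non-differentiable function and the binormal curvature flow}, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem[BM]{BM} D. Bilman and P. D. Miller, {\it A robust inverse scattering transform for the focusing nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. 72 (2019).
\bibitem[CH]{CH} F. Chamizo and F. de la Hoz, {\it Regular polygonal vortex filament evolution and exponential sums}, arXiv:2403.17758.
\bibitem[DMV]{DMV} E. Danesi, P. Merino and L. Vega, {\it The binormal flow: a toy model for turbulence}, arXiv:2610.13457.
\bibitem[Fa]{Fa} K. Falconer, {\it Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.
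\bibitem[FP]{FP} U. Frisch and G. Parisi, {\it On the singularity structure of fully developed turbulence}, in Turbulence and Predictability in Geophysical Fluid Dynamics and Climate Dynamics, North-Holland, 1985.
\bibitem[GRV]{GRV} S. Guti\'errez, J. Rivas and L. Vega, {\it Formation of singularities and self-similar vortex motion under the localized induction approximation}, Comm. Partial Differential Equations 28 (2003).
\bibitem[GV]{GV} S. Guti\'errez and L. Vega, {\it On the stability of self-similar solutions of 1D cubic Schr\"odinger equations}, Math. Ann. 356 (2013); arXiv:1103.5403.
\bibitem[Ha]{Ha} H. Hasimoto, {\it A soliton on a vortex filament}, J. Fluid Mech. 51 (1972).
\bibitem[HV1]{HV1} F. de la Hoz and L. Vega, {\it Vortex filament equation for a regular polygon}, Nonlinearity 27 (2014).
\bibitem[HV2]{HV2} F. de la Hoz and L. Vega, {\it On the relationship between the one-corner problem and the $M$-corner problem for the vortex filament equation}, J. Nonlinear Sci. 28 (2018).
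\bibitem[Ja]{Ja} S. Jaffard, {\it The spectrum of singularities of Riemann's function}, Rev. Mat. Iberoamericana 12 (1996).
\bibitem[JS1]{JS1} R. L. Jerrard and D. Smets, {\it On Schr\"odinger maps from $T^1$ to $S^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[JS2]{JS2} R. L. Jerrard and D. Smets, {\it On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015).
\bibitem[KPV]{KPV} C. E. Kenig, G. Ponce and L. Vega, {\it On the ill-posedness of some canonical dispersive equations}, Duke Math. J. 106 (2001).
\bibitem[Kr]{Kr} I. M. Krichever, {\it Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys 32 (1977).
\bibitem[Sy]{Sy} A. Sym, {\it Soliton surfaces and their applications}, in Lecture Notes in Physics 239, Springer, 1985.
\bibitem[Yo]{Yo} L. C. Young, {\it An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).
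\bibitem[ZS]{ZS} V. E. Zakharov and A. B. Shabat, {\it Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972).
\end{thebibliography}
\end{document}
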